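\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\cO{\mathcal{O}}
\newcommand\dn[1]{\langle #1\rangle}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\title{Hilbert compression for metabelian and upper-triangular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the torsion-free Baumslag group $B_d(\Z)$ has Hilbert compression exponent exactly $1/(d+1)$. Thus the exponent of a metabelian group, or of an amenable linear group, can be less than $1/2$, and even arbitrarily small. We also show that it is never zero. This settles, for these two classes, the question of Arzhantseva, Guba and Sapir about amenable groups with poor compression. The torsion case is different: $B_d(\Z/p\Z)$ has exponent $1/d$ if $d\le 4$ or $p\ge 2^{d/2}$. The additional dimension in characteristic zero comes from the spaced polynomial property of $1+x+y$, which Erschler, Frisch and Rychnovsky used to study the Poisson boundary. We combine it with unique continuation for characters.
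\end{abstract}

\maketitle

\section{Introduction}

Embeddings into Hilbert space are a basic tool in the study of the large scale geometry of groups. By a theorem of Guentner, Higson and Weinberger \cite{GHW}, every finitely generated linear group admits a coarse embedding of this kind. The quality of such embeddings is measured by the \emph{Hilbert compression exponent} $\alpha(G)$ of Guentner and Kaminker \cite{GK}. This is the supremum of those $\alpha\ge0$ for which there are $c>0$ and a Lipschitz map $F$ from $G$ to a Hilbert space such that
$$
\|F(g)-F(h)\|\ge c\,|g^{-1}h|^{\alpha}
$$
whenever the word length $|g^{-1}h|$ is large enough. It is a quasi-isometry invariant.

The exponent is known for several classical families of solvable linear groups. It equals $1$ for polycyclic groups, solvable Baumslag--Solitar groups and the lamplighter group over $\Z$ (Tessera \cite{Te}). It equals $2/3$ for $\Z\wr\Z$ (Austin, Naor and Peres \cite{ANP,NP1}), and $1/2$ for lamplighter groups over $\Z^d$, $d\ge2$ (Naor and Peres \cite{NP2}). For free metabelian groups it is at least $1/2$ (Sale \cite{Sa}). Sharp upper bounds in these examples follow from the inequality of \cite{ANP}: if simple random walk on an amenable group has speed at least $cn^\beta$, then $\alpha(G)\le 1/(2\beta)$. This inequality never gives a bound below $1/2$.

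Arzhantseva, Guba and Sapir asked whether an amenable group can have exponent $0$, or at least exponent less than $1/2$ (\cite[Question 1.12]{AGS}, see also \cite[Question 5.23]{ADS}). Austin \cite{Au} answered this by constructing a solvable group of derived length four with exponent $0$. Further poorly embeddable amenable groups were found in \cite{OO,BE}, and Brieussel and Zheng \cite{BZ} constructed elementary amenable groups with prescribed exponent. Each of these constructions places a chosen infinite sequence of finite metric spaces inside a group built for the purpose.

Metabelian groups and linear groups leave no room for such choices, since there are only countably many finitely generated ones. To our knowledge, no metabelian group and no amenable linear group was known to have exponent below $1/2$. In this paper we answer both parts of the question for both classes.

We start with the Baumslag groups. For $\Lambda=\Z$ or $\Lambda=\Z/p\Z$, $p$ prime, the group $B_d(\Lambda)$ is generated by the matrices
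$$
\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\0&x_i\end{pmatrix},\qquad
\begin{pmatrix}1&0\\0&1+x_i\end{pmatrix}\qquad(1\le i\le d),
$$
where $x_1,\dots,x_d$ are independent variables over $\Lambda$. These groups are metabelian and finitely presented, see \cite{Ba} and \cite[Section 2]{EFR}. Erschler, Frisch and Rychnovsky \cite{EFR} proved that simple random walks on $B_2(\Z)$ have non-trivial Poisson boundary, unlike those on $B_2(\Z/p\Z)$. Through the speed, this gives $\alpha(B_2(\Z))\le1/2$. We find the exact value in every dimension.

\begin{thmA}
For every $d\ge1$ we have $\alpha(B_d(\Z))=\frac1{d+1}$. Moreover, $\alpha(G)\le\frac1{d+1}$ for every finitely generated group $G$ containing $B_d(\Z)$ as a subgroup.
\end{thmA}

In particular, finitely presented groups of upper-triangular real $2\times2$ matrices can have arbitrarily small exponent. The second claim needs no assumption on the distortion of the subgroup. It applies, for example, to $SL_n(\Z[t_1,\dots,t_d])$ for large $n$, see Corollary \ref{cor:SL}.

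In the torsion case our estimate involves the number
$$
\kappa_p=\log_p\frac{2p}{p+1},
$$
which is the codimension in the plane of Pascal's triangle modulo $p$.

\begin{thmB}
For every prime $p$ and every $d\ge1$,
$$
\frac1d\le\alpha(B_d(\Z/p\Z))\le\max\Big\{\frac1d,\frac{\kappa_p}2\Big\}.
$$
In particular, $\alpha(B_d(\Z/p\Z))=1/d$ if $d\le4$ or if $p\ge2^{d/2}$.
\end{thmB}

The other part of the question has a negative answer in our setting. This is much easier, and follows from the standard method of F{\o}lner pairs.

\begin{thmC}
Let $G$ be a finitely generated virtually nilpotent-by-abelian group. Then $\alpha(G)>0$. This holds in particular for all finitely generated metabelian groups, and for all finitely generated amenable linear groups over any field.
\end{thmC}

We now describe the proof of Theorem A and the origin of its ingredients. The key idea of \cite{EFR} is that the products $x^a(1+x)^b$, although highly linearly dependent, have distinct subset sums once $a$ and $b$ are restricted to multiples of $3$. So $B_d(\Z)$ contains cubes indexed by $d+1$ parameters, one more than the number of variables. In \cite{EFR} such cubes give a lower bound for entropy. We use them to find elements of length at least $cn^{d+1}$.

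We then multiply the whole cube by a suitable polynomial. After this, every character that detects an element of the cube must also detect many short elements. It follows that the average Hilbert displacement of each element of the cube is at most $n^{1+o(1)}$. Obtaining non-embeddability from the absence of sparse characters is an idea of Khot and Naor \cite{KN}, which was also used by Austin \cite{Au}. They choose a good linear code, whereas our module is given in advance. To show that it has no harmful sparse characters we prove an arithmetic version of the unique continuation argument of Buhovsky, Logunov, Malinnikova and Sodin \cite{BLMS}. Real-valued unique continuation for the three-term relation that we need was proved by Li and Zhang \cite{LZ}.

For the lower bound we use Tessera's criterion \cite{Te}. It requires an upper bound on word length, which we deduce from the polynomial identity behind the spaced polynomial property.

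Theorem B does not determine the exponent when $d$ is large compared with $p$.

\begin{question}
Is it true that $\alpha(B_d(\Z/p\Z))=\kappa_p/2$ whenever $d\kappa_p>2$?
\end{question}

\section{Preliminaries}

\subsection{Notation and normal forms in Baumslag groups}

Put
$$
M=\Lambda[x_i^{\pm1},(1+x_i)^{-1}:1\le i\le d],\qquad \cO=\Lambda[x^{\pm1},(1+x)^{-1}].
$$
For $v=(v_1,\dots,v_d)$ with $v_i=(a_i,b_i)\in\Z^2$ we write $u^v=\prod_i x_i^{a_i}(1+x_i)^{b_i}$, and we call these elements \emph{monomials}. In the same way $u^{(a,b)}=x^a(1+x)^b\in\cO$. The group $B_d(\Lambda)$ is isomorphic to $M\rtimes\Z^{2d}$, with the product
$$
(m,v)(m',v')=(m+u^vm',v+v').
$$
We use the generating set formed by $\delta=(1,0)$, the standard basis of $\Z^{2d}$, and their inverses. We identify $m\in M$ with $(m,0)$. If $m=\sum c_vu^v$ with $c_v\in\Z$, then $|m|$ is at most $\sum|c_v|$ plus the length of any closed path in $\Z^{2d}$ through $0$ and the support of $(c_v)$.

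Let $Q_R=[-R,R]^{2d}\cap\Z^{2d}$, and let $M_R$ be the additive group generated by the $u^v$, $v\in Q_R$. The ball of radius $R$ in a group is denoted by $\mathcal B(R)$. A \emph{character} is a homomorphism to $\R/\Z$, and $\dn{\theta}\in[0,1/2]$ is the distance from $\theta\in\R/\Z$ to $0$. The letters $c,C$ denote positive constants, independent of the scales $n,N,R$, which may change from line to line.

For $w=(a,b)\in\Z^2$ and $\ell\ge1$, the \emph{$\ell$-th row below $w$} is the set $\{(a+i,b-\ell+1):0\le i<\ell\}$. The \emph{triangle} $T_\ell(w)$ is the union of the first $\ell$ rows, and the $\ell$-th row is its \emph{base}. Each triangle $T_2(w)$ carries the \emph{elementary relation}
\begin{equation}\label{eq:pascal}
u^{(a,b)}=u^{(a,b-1)}+u^{(a+1,b-1)}.
\end{equation}

\begin{remark}\label{rem:triangle}
Using only the elementary relations inside a triangle $T$, we can push any combination of monomials of $T$ down to the base, one row at a time. The monomials of the base are linearly independent. Hence these elementary relations generate all linear relations between the monomials of $T$. For $\Lambda=\Z$ this holds with integer and with real coefficients. Note also that $[-r,r]^2\subset T_{4r+1}((-r,3r))\subset[-3r,3r]^2$.
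\end{remark}

\subsection{Embeddings, negative definite functions and characters}

\begin{definition}
A function $\psi$ on a finitely generated group $H$ is \emph{admissible} if $\psi(g)\le|g|^2$ for all $g$, and there is a map $\Phi$ from $H$ to a Hilbert space such that $\psi(g^{-1}g')=\|\Phi(g)-\Phi(g')\|^2$ for all $g,g'$.
\end{definition}

For such a function $\sqrt\psi$ is symmetric and subadditive. In particular, on $B_d(\Lambda)$ we have
\begin{equation}\label{eq:conj}
\sqrt{\psi(u^vm)}\le\sqrt{\psi(m)}+2\|v\|_1 .
\end{equation}
The next lemma is Gromov's averaging argument, see \cite[Proposition 4.4]{CTV}.

\begin{lemma}\label{lem:average}
Let $H$ be a finitely generated amenable subgroup of a finitely generated group $G$, and let $0<\alpha<\alpha(G)$. Then there is an admissible $\psi$ on $H$ such that $\psi(g)\ge c|g|_G^{2\alpha}$ whenever $|g|_G$ is large enough.
\end{lemma}

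\begin{proof}
Take $F$ as in the definition of $\alpha(G)$, rescaled so that its restriction to $H$ is $1$-Lipschitz for the word metric of $H$. Let $\psi(g)$ be the value of a right invariant mean on the bounded function $h\mapsto\|F(hg)-F(h)\|^2$, $h\in H$. Both bounds on $\psi$ are clear. The kernel $\psi(g^{-1}g')$ is the mean of $\|F(hg)-F(hg')\|^2$. So it is conditionally negative definite and vanishes on the diagonal, and hence it is a squared Hilbert distance.
\end{proof}

All random variables with values in $M$ will take finitely many values.

\begin{lemma}\label{lem:characters}
Let $\psi$ be admissible on $B_d(\Lambda)$, and let $Y,Z$ be random elements of $M$.
\begin{enumerate}
\item If $\E\sin^2\pi\chi(Y)\le K\,\E\sin^2\pi\chi(Z)$ for every character $\chi$ of $M$, then $\E\psi(Y)\le K\,\E\psi(Z)$.
\item If $Y$ and $Z$ are independent and symmetric, then $\E\psi(Y+Z)\le\E\psi(Y)+\E\psi(Z)$.
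\end{enumerate}
\end{lemma}

\begin{proof}
By the theorems of Schoenberg and Bochner, for each $t>0$ there is a probability measure $\nu_t$ on the dual of $M$ with $e^{-t\psi(m)}=\int\cos2\pi\chi(m)\,d\nu_t(\chi)$. Therefore
$$
\psi(m)=\lim_{t\to0}\frac2t\int\sin^2\pi\chi(m)\,d\nu_t(\chi).
$$
This gives (1), and reduces (2) to the functions $1-\cos2\pi\chi$. For these, (2) is the inequality $1-yz\le(1-y)+(1-z)$, where $y=\E\cos2\pi\chi(Y)\le1$ and $z=\E\cos2\pi\chi(Z)\le1$.
\end{proof}

\section{Cube independence and estimates of compression}

We recall the following notion from \cite{EFR}, in additive notation.

\begin{definition}
Elements $\gamma_1,\dots,\gamma_r$ of an abelian group are \emph{cube independent} if the $2^r$ \emph{subsums} $\sum\varepsilon_i\gamma_i$, $\varepsilon_i\in\{0,1\}$, are pairwise distinct.
\end{definition}

\begin{lemma}[Upper estimate for compression]\label{lem:upper}
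Suppose that for infinitely many $n$ the group $M$ contains $n^k$ cube independent elements such that $\psi(m)\le Cn^\beta$ for each of their subsums $m$ and each admissible $\psi$ on $B_d(\Lambda)$. Then $\alpha(G)\le\beta/(2k)$ for every finitely generated group $G$ containing $B_d(\Lambda)$.
\end{lemma}

\begin{proof}
There are $2^{n^k}$ subsums, and balls in $G$ grow at most exponentially. So some subsum satisfies $|m|_G\ge cn^k$. If $0<\alpha<\alpha(G)$, Lemma \ref{lem:average} gives $cn^{2k\alpha}\le Cn^\beta$ for infinitely many $n$.
\end{proof}

We will compare the subsums with random configurations in a plane. Let $\xi_w$, $w\in\Z^2$, be independent variables equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Then $\E e^{2\pi i\xi_w\theta}=\cos^2\pi\theta$. Put
$$
Y_R=\sum_{0\le a,b<R}\xi_{(a,b)}\,x_1^a(1+x_1)^b\in M .
$$

\begin{lemma}\label{lem:plane}
If $\psi$ is admissible and $R$ is a power of $2$, then $\E\psi(Y_R)\le R^2(1+4\log_2R)^2$.
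\end{lemma}

\begin{proof}
Put $s(R)=(\E\psi(Y_R))^{1/2}$, so that $s(1)\le1$. The variable $Y_{2R}$ is a sum of four independent symmetric variables, each distributed as $u^vY_R$ for some $v$ with $\|v\|_1\le2R$. By Lemma \ref{lem:characters}(2) and \eqref{eq:conj}, we have $s(2R)^2\le4(s(R)+4R)^2$. Thus $s(2R)/(2R)\le s(R)/R+4$.
\end{proof}

The opposite estimate is a special case of the results of Tessera \cite{Te}. We include the short proof.

\begin{lemma}[Lower estimate for compression]\label{lem:lower}
Let $G$ be finitely generated and $k\ge1$. Suppose that for all large $R$ there is a non-empty set $A\subset\mathcal B(CR^k)$ with $|A\,\mathcal B(R)|\le C|A|$. Then $\alpha(G)\ge1/k$.
\end{lemma}

\begin{proof}
The function $\max(0,R-\operatorname{dist}(\cdot,A))$ has $\ell^2$-norm at least $R|A|^{1/2}$. Right translation by a generator changes it by at most $1$, and only on $A\,\mathcal B(R)$. Let $f_R$ be this function normalised in $\ell^2(G)$, and let $\rho$ be the right regular representation. Then $\|\rho(s)f_R-f_R\|\le\sqrt C/R$ for each generator $s$. If $|g|>2(CR^k+R)$, the supports of $\rho(g)f_R$ and $f_R$ are disjoint. Hence the map
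$$
F(g)=\bigoplus_{j\ge j_0}\frac{2^j}{j}\big(\rho(g)f_{2^j}-f_{2^j}\big)
$$
satisfies $\|F(g)-F(h)\|=\|F(g^{-1}h)\|$, is Lipschitz, and has $\|F(g)\|\ge c|g|^{1/k}/\log|g|$ for large $|g|$.
\end{proof}

\section{The polynomial $1+x+y$}

In this section $\Lambda=\Z$. We work in the ring $\cO$ and put $y=-1-x$, so that $x^ay^b=\pm u^{(a,b)}$.

\subsection{Spacing and averaging}

Proposition 5.7 of \cite{EFR} states that $1+X+Y$ has the \emph{spaced polynomial property} with constant $3$: if $P\ne0$ is a Laurent polynomial with coefficients in $\{0,\pm1\}$, then $1+X+Y$ does not divide $P(X^3,Y^3)$. Substituting $X=x$ and $Y=y$, we can restate it as follows.

\begin{proposition}[Erschler, Frisch, Rychnovsky]\label{prop:EFR}
Any finite family of distinct monomials of the form $x^{3a}(1+x)^{3b}$ is cube independent in $\cO$.
\end{proposition}

Their proof uses the multiple $(1+X^3+Y^3)^3-27X^3Y^3$ of $1+X+Y$, in which the coefficient $-21$ of $X^3Y^3$ exactly balances all the other coefficients. This balance also means that each monomial is, up to signs, an average of other monomials. We use this in the simpler form
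\begin{equation}\label{eq:average}
1=\frac{1+x^3+y^3}{3xy}=\frac13\big(x^{-1}y^{-1}+x^2y^{-1}+x^{-1}y^2\big).
\end{equation}
Its first consequence is that a character which is moderately small on monomials is exponentially small on high powers of $1-x^3$.

\begin{lemma}\label{lem:amplify}
There is a constant $C_1$ with the following property. Let $N\ge1$, let $\chi$ be a character of $\cO$, and let $\eta$ be the maximum of $\dn{\chi(u^w)}$ over $w\in[-C_1N,C_1N]^2$. If $\eta<1/3$, then
$$
\dn{\chi((1-x^3)^Nu^v)}\le2^{-N}\eta\qquad\text{for all }v\in[-N,N]^2.
$$
\end{lemma}

\begin{proof}
Write $\|P\|_1$ for the sum of the absolute values of the coefficients of a polynomial $P$. The norm $\|(1-X)(\frac{1+X}2)^k\|_1$ is twice the largest of the numbers $2^{-k}\binom ki$, so it tends to $0$. Hence
$$
\Big\|(1-X)\Big(\frac{1+X+Y}3\Big)^t\Big\|_1=\sum_{k=0}^t\binom tk\Big(\frac23\Big)^k\Big(\frac13\Big)^{t-k}\Big\|(1-X)\Big(\frac{1+X}2\Big)^k\Big\|_1
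$$
tends to $0$ as $t\to\infty$. Fix $t$ for which it is at most $1/2$. Multiplying $1-x^3$ by the $t$-th power of \eqref{eq:average}, we write it as a real combination of monomials from $[-2t-3,2t+3]^2$, with coefficients of $\ell^1$-norm at most $1/2$. Therefore $f=(1-x^3)^Nu^v$ is a real combination of monomials from $[-r,r]^2$, $r=(2t+4)N$, with coefficients of $\ell^1$-norm at most $2^{-N}$. Of course $f$ is also an integer combination of monomials from this square.

Put $C_1=3(2t+4)$ and take a triangle $T$ with $[-r,r]^2\subset T\subset[-C_1N,C_1N]^2$. For $w\in T$ let $h(w)\in[-\eta,\eta]$ be the lift of $\chi(u^w)$. In each relation \eqref{eq:pascal} inside $T$, the values of $h$ on the two sides differ by an integer of absolute value at most $3\eta<1$. So $h$ satisfies these relations. By Remark \ref{rem:triangle}, it extends to a linear functional on the real span of the monomials of $T$. The integer representation of $f$ gives $h(f)\equiv\chi(f)$ modulo $1$, and the real one gives $|h(f)|\le2^{-N}\eta$.
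\end{proof}

\subsection{Unique continuation for characters}

A non-zero character of $\cO$ can vanish on most monomials: an example is Pascal's triangle modulo a small prime. We remove such examples by multiplying by factorials. For $n\ge2$ a power of $2$, put
$$
L_n=\prod_{\ell\in\{1,2,4,\dots,2n\}}(3\ell)!\,.
$$

\begin{lemma}\label{lem:step}
There is an absolute constant $C_0\ge3$ such that the following holds. Let $E\subset\Z^2$ satisfy $|E\cap T_{3\ell}(w)|<\ell^2$. Then for each $v\in T_{2\ell}(w)$ the element $(3\ell)!\,u^v$ is an integer combination of monomials from $T_\ell(w)\cup(T_{3\ell}(w)\setminus E)$, with coefficients of $\ell^1$-norm at most $(3\ell)^{C_0\ell}$.
\end{lemma}

\begin{proof}
For some $j$ with $\ell<j\le2\ell$, the base of $T_{\ell+j}(w)$ contains fewer than $\ell$ points of $E$. After dividing by a monomial, we may assume that this base consists of the $x^i$, $0\le i<\ell+j$. The base of $T_\ell(w)$ then consists of the $(1+x)^jx^i$, $0\le i<\ell$. Choose distinct exponents $i_1,\dots,i_j$ in $[0,\ell+j)$ corresponding to points outside $E$. For $0\le i<\ell+j$ consider
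$$
P=(3\ell)!\Big((-x)^i-\sum_{s=1}^j\lambda_s(-x)^{i_s}\Big),\qquad
\lambda_s=\prod_{r\ne s}\frac{i-i_r}{i_s-i_r}.
$$
The product $\prod_{r\ne s}(i_s-i_r)$ divides $i_s!\,(3\ell-i_s)!$, and hence divides $(3\ell)!$. Thus $P$ has integer coefficients. We also have $|\lambda_s|\le(3\ell)^{2\ell}$.

By Lagrange interpolation, $i^e=\sum_s\lambda_si_s^e$ for $0\le e<j$. This says that $(x\frac d{dx})^eP$ vanishes at $x=-1$ for $e<j$. So $P=(1+x)^jP'$, where $P'\in\Z[x]$ has degree less than $\ell$. Expanding $(1+x)^{-j}$ as a power series up to degree $\ell-1$, we get $\|P'\|_1\le2^{3\ell}\|P\|_1$. We have thus written $(3\ell)!\,x^i$ as an integer combination of the $x^{i_s}$ and the base of $T_\ell(w)$, with coefficients of $\ell^1$-norm at most $(3\ell)^{C\ell}$.

Finally, each monomial of $T_{2\ell}(w)\subset T_{\ell+j}(w)$ is an integer combination of the $x^i$, $0\le i<\ell+j$, with coefficients of $\ell^1$-norm at most $2^{3\ell}$.
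\end{proof}

\begin{proposition}\label{prop:UC}
There is a constant $C_2$ with the following property. Let $n\ge2$ be a power of $2$, let $0\le k<n$, and let $\chi$ be a character of $\cO$. Then at least $n^2/(18\log_2n)$ points $v\in[-6n,6n]^2$ satisfy
$$
\dn{\chi(u^v)}\ge n^{-C_2n}\dn{\chi(L_nx^k)}.
$$
\end{proposition}

\begin{proof}
Put $C_2=16C_0$. Let $E$ be the set of such points, and suppose that $|E|<n^2/(18\log_2n)$. Choose $w=(a,b)$ uniformly among the $n^2$ points with $-n<a\le0$ and $2n\le b<3n$. Observe that $(k,0)\in T_{4n}(w)$ and $T_{6n}(w)\subset[-6n,6n]^2$.

Since $|T_{3\ell}(w)|\le6\ell^2$, the expectation of $|E\cap T_{3\ell}(w)|$ is at most $6\ell^2|E|/n^2$. So $|E\cap T_{3\ell}(w)|\ge\ell^2$ with probability at most $6|E|/n^2$. There are at most $3\log_2n$ values $\ell\in\{1,2,4,\dots,2n\}$. Hence we can fix $w$ such that the assumption of Lemma \ref{lem:step} holds for all of them. The case $\ell=1$ shows that $w\notin E$.

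Say that an element has \emph{cost at most $K$} if it is an integer combination of monomials from $[-6n,6n]^2\setminus E$ with coefficients of $\ell^1$-norm at most $K$. For $\ell\le 4n$ a power of $2$, let $D_\ell$ and $K_\ell$ be the products of $(3\ell')!$ and of $(3\ell')^{C_0\ell'}$, respectively, over the powers $\ell'<\ell$ of $2$. We claim that $D_\ell u^v$ has cost at most $K_\ell$ for all $v\in T_\ell(w)$.

For $\ell=1$ this holds because $w\notin E$. Suppose that it holds for some $\ell\le2n$. Since $D_\ell\le K_\ell$, the same bound holds for $v\in T_{3\ell}(w)\setminus E$. Multiplying the conclusion of Lemma \ref{lem:step} by $D_\ell$, we obtain the claim for $2\ell$.

For $\ell=4n$ we see that $L_nx^k$ has cost at most $(6n)^{4C_0n}\le n^{C_2n}$. By the definition of $E$, this gives $\dn{\chi(L_nx^k)}<\dn{\chi(L_nx^k)}$, a contradiction.
\end{proof}

\section{Torsion-free Baumslag groups}

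In this section we prove Theorem A. We still assume that $\Lambda=\Z$.

\subsection{Cubes that every embedding compresses}

Let $n\ge2$ be a power of $2$. Let $N$ be the least integer such that
\begin{equation}\label{eq:N}
N\ge3n,\qquad 2^N\ge n^{d+1}\,n^{(d-1)C_2n}.
\end{equation}
Then $N\le Cn\log n$. Consider the $n^{d+1}$ elements
\begin{equation}\label{eq:cube}
(1-x_1^3)^Nx_1^{3a}(1+x_1)^{3b}\prod_{i=2}^dL_nx_i^{k_i},\qquad 0\le a,b,k_2,\dots,k_d<n.
\end{equation}

\begin{proposition}\label{prop:cube}
The elements \eqref{eq:cube} are cube independent. For each of their subsums $m$ and each admissible $\psi$ we have $\psi(m)\le Cn^2(\log n)^{d+3}$.
\end{proposition}

\begin{proof}
Suppose that two subsums coincide. Cancel the common factor $L_n^{d-1}(1-x_1^3)^N$ and compare the coefficients of each $x_2^{k_2}\cdots x_d^{k_d}$. By Proposition \ref{prop:EFR}, the two subsums have the same terms.

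Let $R$ be the power of $2$ with $C_1N<R\le2C_1N$. Let $V$ be uniform on the integer points of $[-6n,6n]^{2(d-1)}$ and independent of the $\xi_w$. Put
$$
Z=\sum_{w\in[-R,R)^2}\xi_w\,u^{(w,V)}.
$$
Given $V$, this is distributed as $Y_{2R}$ multiplied by a monomial with exponents of size $O(R)$. By Lemma \ref{lem:plane} and \eqref{eq:conj},
$$
\E\psi(Z)\le CR^2(\log R)^2\le Cn^2(\log n)^4.
$$
In view of Lemma \ref{lem:characters}(1), it remains to show that every character $\chi$ of $M$ satisfies
\begin{equation}\label{eq:compare}
\sin^2\pi\chi(m)\le C(\log n)^{d-1}\,\E\sin^2\pi\chi(Z).
\end{equation}

Put $\tau=\dn{\chi(m)}$. One of the elements \eqref{eq:cube}, say $\gamma$, has $\dn{\chi(\gamma)}\ge n^{-d-1}\tau$. Write $\gamma=f(x_1)\prod_{i\ge2}L_nx_i^{k_i}$. Apply Proposition \ref{prop:UC} to the character
$$
g\mapsto\chi\Big(f(x_1)\,g(x_2)\prod_{i\ge3}L_nx_i^{k_i}\Big)
$$
of $\cO$. This replaces the factor $L_nx_2^{k_2}$ by a monomial in at least $n^2/(18\log_2n)$ ways. For each of them do the same with $x_3$, and so on. By \eqref{eq:N}, we obtain a set $\mathcal V\subset[-6n,6n]^{2(d-1)}$ with
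$$
|\mathcal V|\ge\Big(\frac{n^2}{18\log_2n}\Big)^{d-1},\qquad
\dn{\chi(f(x_1)u^{(0,v)})}\ge2^{-N}\tau\quad\text{for all }v\in\mathcal V.
$$
For $d=1$ this step is empty and $\mathcal V$ is a single point.

Fix $v\in\mathcal V$ and apply Lemma \ref{lem:amplify} to the character $g\mapsto\chi(g(x_1)u^{(0,v)})$. The number $\eta$ of that lemma must be at least $\min(1/3,\tau)\ge\tau/2$. So $\dn{\chi(u^{(w,v)})}\ge\tau/2$ for some $w\in[-R,R)^2$, and
$$
2\,\E\big[\sin^2\pi\chi(Z)\,\big|\,V=v\big]=1-\prod_{w\in[-R,R)^2}\cos^2\pi\chi(u^{(w,v)})\ge\sin^2\frac{\pi\tau}2\ge\tau^2.
$$
The probability that $V\in\mathcal V$ is at least $c(\log n)^{1-d}$, and $\sin^2\pi\chi(m)\le\pi^2\tau^2$. This proves \eqref{eq:compare}.
\end{proof}

\subsection{Word length and F{\o}lner pairs}

The group $M_R$ is a lattice in its real span inside $\R(x_1,\dots,x_d)$. By Remark \ref{rem:triangle}, its rank is at most $(4R+1)^d$. On this span we consider the norm
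$$
\|m\|_R=\min\Big\{\sum_{v\in Q_R}|c_v| \;:\; c_v\in\R,\ m=\sum_{v\in Q_R}c_vu^v\Big\}.
$$

\begin{proposition}\label{prop:length}
For all $R\ge1$ and $m\in M_R$ we have $|m|\le\|m\|_R+CR^{d+1}$.
\end{proposition}

\begin{proof}
Take a triangle $T$ with $[-R-2,R+2]^2\subset T\subset[-3R-6,3R+6]^2$. Let $S_0$ be its base, and let $S$ be the union of $S_0$ and the frame $\{w:R<\|w\|_\infty\le R+2\}$. Then $|S|\le CR$. Let $W\subset T^d$ consist of the points $(v_1,\dots,v_d)$ such that $v_i\in S$ for all but at most one $i$. This set is a union of at most $d|S|^{d-1}$ copies of $T$. Each copy can be reached from $0$ and traversed in $O(R^2)$ steps. So some closed path of length at most $CR^{d+1}$ passes through $0$ and all of $W$.

First we move a real representation of $m$ to $S^d$. Consider the random walk on $\Z^2$ with equally likely steps $(-1,-1)$, $(2,-1)$, $(-1,2)$. Start it at $w\in[-R,R]^2$ and stop it when it leaves this square, which happens almost surely, at a point of the frame. By \eqref{eq:average}, the value of $x^ay^b$ along the stopped walk is a bounded martingale in a finite-dimensional space. Hence $u^w$ is a convex combination of the elements $\pm u^{w'}$, $w'\in S$. Applying this in each variable, we obtain a real vector $c'$, supported on $S^d$, such that
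$$
m=\sum_vc'_vu^v,\qquad\|c'\|_1\le\|m\|_R.
$$

Now push $c'$ down to the base in the first variable. This uses only elementary relations inside $T\times S^{d-1}\subset W$, and the result is supported on $S_0\times S^{d-1}\subset S^d$. Continue with the other variables. We arrive at a vector
$$
c=c'+\sum_\varrho t_\varrho\,\varrho,\qquad t_\varrho\in\R,
$$
supported on $S_0^d$. Here $\varrho$ runs over the at most $CR^{d+1}$ elementary relations in our copies of $T$, regarded as integer vectors of $\ell^1$-norm $3$. The monomials of $S_0^d$ are linearly independent over $\R$, and $m$ is an integer combination of them. So $c$ is an integer vector. Therefore
$$
c''=c-\sum_\varrho\lfloor t_\varrho\rfloor\varrho=c'+\sum_\varrho(t_\varrho-\lfloor t_\varrho\rfloor)\varrho
$$
is an integer vector which represents $m$. It is supported on $W$, and $\|c''\|_1\le\|m\|_R+CR^{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
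The upper bound, for $B_d(\Z)$ and for the groups containing it, follows from Proposition \ref{prop:cube} and Lemma \ref{lem:upper}, with $k=d+1$ and any $\beta>2$.

For the lower bound, let $r\le(8R+1)^d$ be the rank of $M_{2R}$, and put $U(h)=\{m\in M_{2R}:\|m\|_{2R}\le h\}$. Take a maximal subset of $U(2h)$ with pairwise distances greater than $h$. Comparing volumes of balls of radii $h/2$ and $5h/2$, we see that it has at most $5^r$ points. Thus $|U(2h)|\le5^r|U(h)|$. Apply this with $h=rR$, and divide $[rR,2rR]$ into $r$ intervals of length $R$. We find $h\le2rR$ such that $|U(h+R)|\le5|U(h)|$.

Put $A=U(h)\times Q_R$. Then $A\,\mathcal B(R)\subset U(h+R)\times Q_{2R}$, so $|A\,\mathcal B(R)|\le5\cdot4^d|A|$. By Proposition \ref{prop:length}, $A\subset\mathcal B(CR^{d+1})$. Lemma \ref{lem:lower} gives $\alpha(B_d(\Z))\ge1/(d+1)$.
\end{proof}

The groups in the next statement are finitely generated by a theorem of Suslin \cite{Su}.

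\begin{corollary}\label{cor:SL}
If $n\ge3^d+2$, then $\alpha(SL_n(\Z[t_1,\dots,t_d]))\le1/(d+1)$.
\end{corollary}

\begin{proof}
Put $t=(x^3-3x-1)/(x^2+x)\in\cO$. Then $x$ is a root of Shanks' cubic $X^3-tX^2-(t+3)X-1$, see \cite{Sh}. This polynomial takes the values $-1$ and $1$ at $X=0$ and $X=-1$. So $x$ and $1+x$ are units of $\Z[t][x]$, and this ring is $\cO$. Since $t$ is a rational function of degree $3$, the ring $\cO$ is free of rank $3$ over $\Z[t]$. Hence $M$ is free of rank $3^d$ over $\Z[t_1,\dots,t_d]$. The affine action on $M$ embeds $B_d(\Z)$ in $GL_{3^d+1}$ over this ring, and therefore in $SL_{3^d+2}$.
\end{proof}

\section{Baumslag groups in positive characteristic}

In this section $\Lambda=\Z/p\Z$ and $\kappa=\kappa_p$, so that $p^{2-\kappa}=p(p+1)/2$. Characters are now linear functionals with values in $\Z/p\Z$, and we can no longer multiply by factorials. Instead we show that no character is much sparser than Pascal's triangle. The count within a single row below is a form of the weight inequality of Massey, Costello and Justesen \cite{MCJ}.

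\begin{lemma}\label{lem:UCp}
Let $\chi$ be a character of $\cO$ with $\chi(1)\ne0$. For every $n\ge1$, at least $n^{2-\kappa}/(338p^2)$ points $v\in[-3n,3n]^2$ satisfy $\chi(u^v)\ne0$.
\end{lemma}

\begin{proof}
Let $E=\{v:\chi(u^v)\ne0\}$. Consider the points $w=(a,b)$ with $0\le b<n$ and $-b\le a\le0$. There are at least $n^2/2$ of them. For each one let $\ell=\ell(w)$ be minimal such that $T_\ell(w)$ meets $E$. We have $\ell\le n$, since $0\in T_{b+1}(w)$. For $j\ge0$ and $0\le i<\ell$ put
$$
g_j(i)=(-1)^i\chi(u^{(a+i,\,b-\ell+1-j)}).
$$
By \eqref{eq:pascal} and the minimality of $\ell$, the function $g_0$ is a non-zero constant. Also $g_{j+1}(i+1)=g_{j+1}(i)-g_j(i)$. By induction,
$$
g_j(i)=\sum_{e\le j}c_{j,e}\binom ie,\qquad c_{j,j}\ne0 .
$$

Let $q=p^k$ satisfy $q\le\ell<pq$. For $i,j<q$ denote by $i_s,j_s$, $0\le s<k$, the digits in base $p$. By Lucas' theorem, $g_j(i)$ is a polynomial over $\Z/p\Z$ in the digits of $i$. Its leading term, in the lexicographic order which starts with the highest digit, is a non-zero multiple of $\prod_si_s^{j_s}$. Such a polynomial is non-zero at no fewer than $\prod_s(p-j_s)$ points. Indeed, apply induction to its leading coefficient with respect to $i_{k-1}$. Wherever this coefficient is non-zero, at most $j_{k-1}$ values of $i_{k-1}$ give a root.

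Summing over $j<q$, we find at least
$$
\Big(\frac{p(p+1)}2\Big)^k=q^{2-\kappa}\ge p^{-2}\ell^2n^{-\kappa}
$$
points of $E$ in the square $w+[-2\ell,2\ell]^2\subset[-3n,3n]^2$. By the Vitali covering lemma, we can select disjoint squares among these whose threefold dilates cover all our points $w$. For the selected squares $\sum(13\ell(w))^2\ge n^2/2$. Adding their contributions proves the lemma.
\end{proof}

For a finite subgroup $H\subset M$, let $\bar\psi(H)$ be the average of $\psi$ over $H$. The average of $\sin^2\pi\chi$ over $H$ is $1/2$ if $\chi|_H\ne0$, and $0$ otherwise. In particular, Lemma \ref{lem:characters}(1) gives
\begin{equation}\label{eq:max}
\psi(m)\le2\bar\psi(H)\qquad\text{for }m\in H.
\end{equation}

\begin{proposition}\label{prop:recursion}
There is $C_3=C_3(d,p)$ such that, for every admissible $\psi$ and all powers $q,R$ of $p$,
$$
\bar\psi(M_{qR})\le C_3\,q^{d\kappa}\big(\bar\psi(M_R)+q^2R^2\big).
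$$
\end{proposition}

\begin{proof}
Let $\chi$ be non-zero on $M_{qR}$, and take $v\in Q_{qR}$ with $\chi(u^v)\ne0$. Since $R$ is a power of $p$, the map $m\mapsto\chi(u^vm^R)$ is a character of $M$, and it is non-zero at $1$. Apply Lemma \ref{lem:UCp} to it, one variable at a time. We obtain at least $cq^{d(2-\kappa)}$ points $w\in Q_{3q}$ with $\chi(u^{v+Rw})\ne0$.

Write $v=Rv'+v''$ with $v'\in Q_q$ and $v''\in Q_R$. For each of these $w$ we have $v'+w\in Q_{4q}$, and $\chi$ is non-zero on $u^{R(v'+w)}M_R$. So if $V$ is uniform on $Q_{4q}$, then $\chi$ is non-zero on $u^{RV}M_R$ with probability at least $cq^{-d\kappa}$, where $c$ depends only on $d$ and $p$. By Lemma \ref{lem:characters}(1),
$$
\bar\psi(M_{qR})\le c^{-1}q^{d\kappa}\,\E\,\bar\psi(u^{RV}M_R),
$$
and the claim follows from \eqref{eq:conj}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Fix $\beta>\max(2,d\kappa)$, and a power $q>1$ of $p$ with $C_3q^{d\kappa}\le q^\beta/2$. Choose $C\ge q^2$ such that $|m|^2\le C$ on the finite group $M_1$. By Proposition \ref{prop:recursion} and induction, $\bar\psi(M_n)\le Cn^\beta$ for every power $n$ of $q$ and every admissible $\psi$. The $n^d$ elements $x_1^{k_1}\cdots x_d^{k_d}$, $0\le k_i<n$, are cube independent and lie in $M_n$. By \eqref{eq:max} and Lemma \ref{lem:upper}, the exponent is at most $\beta/(2d)$. This gives the upper bound.

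For the lower bound put $A=M_{2R}\times Q_R$. Then $A\,\mathcal B(R)\subset M_{2R}\times Q_{2R}$, so $|A\,\mathcal B(R)|\le4^d|A|$. By Remark \ref{rem:triangle}, each element of $M_{2R}$ is a combination, with coefficients in $\{0,\dots,p-1\}$, of monomials from a product of $d$ segments of length $8R+1$ inside $Q_{6R}$. Thus $A\subset\mathcal B(CR^d)$, and Lemma \ref{lem:lower} applies.

The two bounds agree when $(2p/(p+1))^d\le p^2$. This holds if $p^2\ge2^d$, which covers $d\le4$ for $p\ge5$. It also holds for $d\le4$ and $p=2,3$, since $(4/3)^4<4$ and $(3/2)^4<9$.
\end{proof}

\section{General metabelian and linear groups}

It remains to show that the exponent cannot vanish. By the Tits alternative \cite{Ti}, a finitely generated amenable linear group is virtually solvable. By the Lie--Kolchin--Malcev theorem \cite[Section 15.1]{Ro}, it then has a finite index subgroup which is upper-triangular over the algebraic closure, and hence nilpotent-by-abelian. So it is enough to prove the first claim of Theorem C.

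\begin{lemma}\label{lem:nilpotent}
Let $\Omega$ be a set of $r$ elements in a nilpotent group of class at most $k$. Then $|\Omega^h|\le(h^k+1)^{(r+1)^k}$ for all $h\ge1$.
\end{lemma}

\begin{proof}
By Magnus' theorem \cite[Chapter 5]{MKS}, sending the generators to $1+X_i$ embeds the free nilpotent group of class $k$ and rank $r$ into the units of $\Z\langle X_1,\dots,X_r\rangle$ modulo terms of degree greater than $k$. The image of a product of $h$ generators has at most $(r+1)^k$ coefficients, and each of them is an integer between $0$ and $h^k$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Passing to a finite index subgroup does not change the exponent. So we may assume that there is a surjection $\pi:G\to\Z^D$ whose kernel is nilpotent, of class at most $k$. For $v\in\Z^D$ choose $\sigma(v)\in\pi^{-1}(v)$ with $|\sigma(v)|\le C\|v\|_\infty$. Here $Q_R$ denotes the cube $[-R,R]^D$ in $\Z^D$. Let $\Omega\subset\ker\pi$ consist of the identity and the elements
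$$
\sigma(v)\,s\,\sigma(v+\pi(s))^{-1},
$$
where $v\in Q_{2R}$ and $s$ runs over a finite symmetric generating set of $G$. Then $|\Omega|\le CR^D$ and $\Omega\subset\mathcal B(CR)$. For every $h\ge0$,
$$
\Omega^h\sigma(Q_R)\,\mathcal B(R)\subset\Omega^{h+R}\sigma(Q_{2R}).
$$

Put $J=R^{kD+1}$. By Lemma \ref{lem:nilpotent}, $\log_2|\Omega^{JR}|\le CR^{kD}\log R<J$ for large $R$. Hence there is $h=jR$, $0\le j<J$, with $|\Omega^{h+R}|\le2|\Omega^h|$. The set $A=\Omega^h\sigma(Q_R)$ has $|\Omega^h||Q_R|$ elements, so $|A\,\mathcal B(R)|\le2^{D+1}|A|$. It lies in $\mathcal B(CR^{kD+3})$. By Lemma \ref{lem:lower}, $\alpha(G)\ge1/(kD+3)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} G. Arzhantseva, C. Dru\c{t}u, M. Sapir, \emph{Compression functions of uniform embeddings of groups into Hilbert and Banach spaces}, J. Reine Angew. Math. 633 (2009).

\bibitem{AGS} G. Arzhantseva, V. Guba, M. Sapir, \emph{Metrics on diagram groups and uniform embeddings in a Hilbert space}, Comment. Math. Helv. 81 (2006).

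\bibitem{Au} T. Austin, \emph{Amenable groups with very poor compression into Lebesgue spaces}, Duke Math. J. 159 (2011).

\bibitem{ANP} T. Austin, A. Naor, Y. Peres, \emph{The wreath product of $\Z$ with $\Z$ has Hilbert compression exponent $2/3$}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem{BE} L. Bartholdi, A. Erschler, \emph{Distortion of imbeddings of groups of intermediate growth into metric spaces}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{Ba} G. Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. 35 (1972).

\bibitem{BZ} J. Brieussel, T. Zheng, \emph{Speed of random walks, isoperimetry and compression of finitely generated groups}, Ann. of Math. 193 (2021).

\bibitem{BLMS} L. Buhovsky, A. Logunov, E. Malinnikova, M. Sodin, \emph{A discrete harmonic function bounded on a large portion of $\Z^2$ is constant}, Duke Math. J. 171 (2022).

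\bibitem{CTV} Y. de Cornulier, R. Tessera, A. Valette, \emph{Isometric group actions on Hilbert spaces: growth of cocycles}, Geom. Funct. Anal. 17 (2007).

\bibitem{EFR} A. Erschler, J. Frisch, M. Rychnovsky, \emph{Poisson boundary for upper-triangular groups}, arXiv:2305.13231.

\bibitem{GHW} E. Guentner, N. Higson, S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).

\bibitem{GK} E. Guentner, J. Kaminker, \emph{Exactness and uniform embeddability of discrete groups}, J. London Math. Soc. 70 (2004).

\bibitem{KN} S. Khot, A. Naor, \emph{Nonembeddability theorems via Fourier analysis}, Math. Ann. 334 (2006).

\bibitem{LZ} L. Li, L. Zhang, \emph{Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle}, Duke Math. J. 171 (2022).

\bibitem{MKS} W. Magnus, A. Karrass, D. Solitar, \emph{Combinatorial group theory}, Interscience, 1966.

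\bibitem{MCJ} J. Massey, D. Costello, J. Justesen, \emph{Polynomial weights and code constructions}, IEEE Trans. Inform. Theory 19 (1973).

\bibitem{NP1} A. Naor, Y. Peres, \emph{Embeddings of discrete groups and the speed of random walks}, Int. Math. Res. Not. (2008).

\bibitem{NP2} A. Naor, Y. Peres, \emph{$L_p$ compression, traveling salesmen, and stable walks}, Duke Math. J. 157 (2011).

\bibitem{OO} A. Olshanskii, D. Osin, \emph{A quasi-isometric embedding theorem for groups}, Duke Math. J. 162 (2013).

\bibitem{Ro} D. Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\bibitem{Sa} A. Sale, \emph{Metric behaviour of the Magnus embedding}, Geom. Dedicata 176 (2015).

\bibitem{Sh} D. Shanks, \emph{The simplest cubic fields}, Math. Comp. 28 (1974).

\bibitem{Su} A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. 11 (1977).

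\bibitem{Te} R. Tessera, \emph{Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces}, Comment. Math. Helv. 86 (2011).

\bibitem{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\end{thebibliography}

\end{document}
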